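\documentclass[10pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\pfis}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\fdiag}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
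\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Divided Powers and Symmetric Powers of\\ Rationally Connected Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We use divided powers in Galois cohomology in place of holomorphic forms in
  Mumford's argument on zero-cycles. This gives a unirational complex threefold
  whose motivic zeta function is irrational. We also show that $\CH_0$ is unbounded
  for very general hypersurfaces of logarithmic degree, and for a geometrically
  rational threefold.
\end{abstract}

\section*{Introduction}

Kapranov (\cite{Kap}) attached to a variety $X$ the series
$\zeta_X(T)=\sum_j[\Sym^jX]T^j$, with coefficients in the Grothendieck ring of
varieties. He proved that it is rational for curves, and asked about higher dimensions.
Larsen and Lunts (\cite{LL03}, \cite{LL04}) showed that a smooth projective complex
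surface has a rational zeta function exactly when its Kodaira dimension is $-\infty$,
and Shein (\cite{She}) extended their obstruction to higher dimensions.

These proofs work modulo the class $\LL$ of the affine line, and they tell symmetric
powers apart by counting holomorphic tensors. Rationally connected varieties carry no
such tensors. To our knowledge it has remained open whether a rationally connected
threefold can have an irrational zeta function, and whether a rationally connected
variety of any dimension can have one modulo $\LL$. (From dimension 4 on, blowing up a
surface brings in its zeta function, but this contribution disappears modulo $\LL$.)

The same difficulty arises for zero-cycles. Say that $\CH_0(X)$ is \emph{bounded} if
there is an integer $b$ such that, over every extension of the base field, every
zero-cycle of degree at least $b$ is rationally equivalent to an effective one.
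Mumford (\cite{Mum}) showed that a non-zero holomorphic $2$-form prevents this, while
Colliot-Th\'el\`ene (\cite{CT20}) proved boundedness for geometrically rational surfaces.
Voisin (\cite{Voi}) found Fano hypersurfaces with unbounded $\CH_0$ by specializing to
characteristic 2, where forms reappear, as in \cite{Tot}. This requires the degree to
grow linearly with the dimension.

Our tool is the family of operations on $I^n$ that Garrel (\cite{Gar}) obtains by
twisting the exterior powers of quadratic forms. They induce divided powers $\gamma_j$
on mod 2 cohomology, which in some form go back to Rost and Serre (see also \cite{Kah},
\cite{Via}). If $\alpha$ is a symbol on $X$, its value on the sum of $j$ generic points
has $j$th divided power $\alpha\times\cdots\times\alpha$. This product plays the part
of the top power of Mumford's form.

We construct a smooth projective unirational threefold $X$ such that the classes
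$[\Sym^jX]$, $j\geqslant1$, are algebraically independent modulo $\LL$
(theorem \ref{thm_zeta}). Its zeta function is therefore irrational, which settles both
questions above. We then show that $\CH_0$ is unbounded for a very general hypersurface
of dimension $N\geqslant3$ and degree at least $\log_2N+2$ (theorem \ref{thm_hyp}).
Using Garrel's invariants of semi-factorized forms, we show that it is also unbounded
for a geometrically rational threefold over $\C(s)$ (theorem \ref{thm_rat}), so
Colliot-Th\'el\`ene's theorem stops at dimension 2. Finally, for Brauer classes a
topological argument applies to every rationally connected variety, with a weaker
conclusion (theorem \ref{thm_top}).

The quadrics we use are due to Schreieder (\cite{Sch19}, \cite{Sch21}), who built on
\cite{AM} and \cite{CTO} to prove stable irrationality in the same logarithmic range.
We reprove what we need about them.

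\section*{Notations and some preliminaries}

All fields have characteristic 0. The letter $k$ denotes an algebraically closed field
with a fixed element $t$ transcendental over $\Q$. For $L\supset k$ we write
$H^n(L)=H^n(L,\Z/2)$. This group vanishes for $n>\trdeg_kL$. Since $-1$ is a square,
the symbol $(a_1,\dots,a_n)$ is multilinear and alternating in the square classes of the
$a_i$. It vanishes when the Pfister form $\pfis{a_1,\dots,a_n}$ is isotropic. We use
the Milnor conjectures (\cite{Voe}, \cite{OVV}) freely.

Let $X$ be a smooth projective variety over $K\supset k$. A class in $H^n(K(X))$ is
\emph{unramified} if its residue vanishes at every discrete valuation trivial on $K$.
Such a class can be evaluated at points. With corestriction, this gives homomorphisms
$\CH_0(X_L)\to H^n(L)$ compatible with extensions of $L$ (\cite{Mer}).

For a complex variety $V$, we write $\Br_{\nr}(V)$ for the Brauer group of a smooth
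projective model. A smooth projective rationally connected variety $X$ is simply
connected, and $\Br(X)$ is the torsion subgroup of $H^3(X,\Z)$. By the K\"unneth
formula, the Brauer group of a product of such varieties is the direct sum of those
of the factors.

The sign $\equiv$ denotes congruence modulo $\LL$ in $K_0(\Var_K)$. Stably birational
smooth projective varieties have congruent classes. By \cite{LL03}, this identifies
$K_0(\Var_\C)/(\LL)$ with the monoid ring of stable birational types. We call a power
series \emph{rational} if it is the quotient of a polynomial by a polynomial with
constant term 1.

\section{Divided powers}

\begin{prop}\label{prop_gamma}
  Let $n\geqslant2$. There are maps $\gamma_j:H^n(L)\to H^{nj}(L)$, natural in
  $L\supset k$, such that:
  \begin{enumerate}[label=(\roman*)]
  \item $\gamma_0=1$, $\gamma_1$ is the identity, and $\gamma_j$ kills symbols for
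    $j\geqslant2$;
  \item $\gamma_j(\omega+\omega')=\sum_i\gamma_i(\omega)\gamma_{j-i}(\omega')$;
  \item if $s\in L^*$ and $(s)\cup\omega=(s)\cup\omega'$, then
    $(s)\cup\gamma_j(\omega)=(s)\cup\gamma_j(\omega')$.
  \end{enumerate}
\end{prop}

\begin{proof}
  The invariants $u^{(n)}_{nj}:I^n(L)\to H^{nj}(L)$ of \cite[2.2]{Gar} satisfy the
  analogues of (i) and (ii). For $j\geqslant1$ they vanish on $I^{n+1}(L)$ by
  \cite[6.3]{Gar}, because $-1$ is a square and $n\geqslant2$. So they factor through
  $H^n(L)$.

  For (iii), lift $\omega,\omega'$ to $q,q'\in I^n(L)$. Then $\pfis{s}(q-q')$ lies in
  $I^{n+2}(L)$, so it equals $\pfis{s}q''$ for some $q''\in I^{n+1}(L)$
  (\cite[41.7]{EKM}). Replacing $q'$ with $q'+q''$, we get $\pfis{s}q=\pfis{s}q'$.
  By \cite[11.4]{Gar}, the class $(s)\cup u^{(n)}_{nj}(q)$ depends only on $\pfis{s}q$.
\end{proof}

\begin{defi}
  The \emph{height} $h(\omega)$ of $\omega\in H^n(L)$ is the largest $j$ such that
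  $\gamma_j(\omega)\neq0$.
\end{defi}

A sum of $j$ symbols has height at most $j$. The height can only decrease under a field
extension, and it is unchanged under a purely transcendental one.

\begin{coro}\label{cor_trdeg}
  Let $\omega=\alpha_1+\dots+\alpha_j$ be a sum of symbols in $H^n(L)$, and let
  $k\subset L'\subset L$ be a subfield.
  \begin{enumerate}[label=(\roman*)]
  \item Suppose $\alpha_1\cdots\alpha_j\neq0$. Then $h(\omega)=j$, and if $\omega$ comes
    from $H^n(L')$, then $\trdeg_kL'\geqslant nj$.
  \item Suppose $s\in L'^*$ and $(s)\cup\alpha_1\cdots\alpha_j\neq0$. If $(s)\cup\omega$
    comes from a class over $L'$ that is killed by $L'(\sqrt s)$, then
    $\trdeg_kL'\geqslant nj+1$.
  \end{enumerate}
\end{coro}

\begin{proof}
  We have $\gamma_j(\omega)=\alpha_1\cdots\alpha_j$, and naturality gives (i). In (ii),
  the class over $L'$ has the form $(s)\cup\omega'$. Then
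  $(s)\cup\gamma_j(\omega')\in H^{nj+1}(L')$ is non-zero by
  proposition \ref{prop_gamma}(iii).
\end{proof}

\section{A family of quadrics}\label{sec_quad}

Let $n\geqslant2$ and $m=\lceil(n+1)/2\rceil$. Following \cite{Sch21}, set
\[ g=t\,(x_0^m+\dots+x_n^m)^2-x_0^{2m-n}x_1\cdots x_n. \]
We view $g$ as a function on $\PP^n$ by setting $x_0=1$, and we write
$\alpha=(x_1,\dots,x_n)$. We treat two cases together:
\[ \text{(I)}\ \ K=k,\ \theta=\alpha;\qquad\qquad
   \text{(II)}\ \ K=k(s),\ \theta=(s)\cup\alpha. \]
Let $F=K(x_1,\dots,x_n)$, and let $\pi$ be the Pfister form over $F$ whose slots are
those of $\theta$. Choose $r\geqslant2$ distinct non-empty products $c_1,\dots,c_r$ of
distinct slots, with $c_1=x_1\cdots x_n$. Thus $\fdiag{1,c_1,\dots,c_r}$ is a subform of
$\pi$. Let $q=\fdiag{g,c_1,\dots,c_r}$, and let $Q$ be the affine $K$-variety of dimension
$n+r-1$ given by
\begin{equation}\label{eq_Q}
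  g+c_1y_1^2+\dots+c_ry_r^2=0.
\end{equation}

\begin{lem}[Schreieder]\label{lem_val}
  Let $E/F$ be an extension over which $q$ is isotropic. Let $v$ be a discrete valuation
  of $E$, trivial on $K$ but not on $F$. Then $\theta$ vanishes over the completion $E_v$.
  In particular, $\theta$ is unramified on $K(Q)$.
\end{lem}

\begin{proof}
  Let $P\in\PP^n_K$ be the center of $v$, which is not the generic point. Suppose that $P$
  lies on exactly $c$ coordinate hyperplanes. As symbols are alternating, $\alpha$ does
  not depend on which coordinate is set to 1. So $\alpha$ is a multiple of a symbol
  $(u_1,\dots,u_{n-c})$ whose slots are units at $P$.

  If the closure of $P$ has dimension less than $n-c$, then $(u_1,\dots,u_{n-c})$ in case
  (I), or $(s,u_1,\dots,u_{n-c})$ in case (II), vanishes in the residue field of $P$ by
  transcendence degree. Hence it vanishes over $E_v$.

  Otherwise $P$ is the generic point of an intersection of $c\geqslant1$ coordinate
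  hyperplanes. There the form $g$ restricts to a non-zero square. Since it has even
  degree, the function $g$ is a square in $E_v$. So $q$ is an isotropic subform of $\pi$
  over $E_v$.

  For the last statement, a valuation trivial on $F$ has only units among the slots.
\end{proof}

The next lemma extends Schreieder's non-vanishing argument to products. A similar use of
monomial valuations on products appears in Gabber's appendix to \cite{CT02}.

\begin{lem}\label{lem_prod}
  Let $j\geqslant1$, and let $\alpha_i\in H^n(K(Q^j))$ be the pull-back of $\alpha$ along
  the $i$th projection. Then $\alpha_1\cdots\alpha_j\neq0$ in case (I), and
  $(s)\cup\alpha_1\cdots\alpha_j\neq0$ in case (II).
\end{lem}

\begin{proof}
  Choose a valuation of $k$ which is trivial on $\Q$ and positive on $t$. Take its Gauss
  extension to the field $k(x^{(i)}_l)$ in $nj$ variables, and compose it with the
  lexicographic monomial valuation of the residue field. Call the result $w$, with value
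  group $\Gamma$, and let $E$ be the henselization.

  The $w(x_l^{(i)})$ are independent in $\Gamma/2\Gamma$. Sending a symbol to the exterior
  product of the values of its slots defines a homomorphism
  $H^{nj}(E)\to\Lambda^{nj}(\Gamma/2\Gamma)$. Therefore
  $\alpha_1\cdots\alpha_j\neq0$ over $E$, and its product with $(s)$ is non-zero over
  $E(s)$.

  In each of the $j$ sets of variables, $-g/c_1$ is congruent to 1 modulo the maximal ideal
  of $w$, so it is a square in $E$. All $j$ copies of $q$ are thus isotropic over $E$ in
  case (I), and over $E(s)$ in case (II). So $K(Q^j)$ embeds in a purely transcendental
  extension of that field, where the class remains non-zero.
\end{proof}

\section{Symmetric powers modulo $\LL$}

Symmetric powers are singular, so we must compare their classes with those of their
resolutions. We believe that proposition \ref{prop_res} is also contained in \cite{She},
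and we include a proof.

\begin{lem}\label{lem_weil}
  Let $K'$ be an \'etale $K$-algebra, and let $V$ be a quasi-projective $K'$-scheme with
  $[V]\equiv1$. Then the Weil restriction satisfies $[R_{K'/K}V]\equiv1$.
\end{lem}

\begin{proof}
  We use induction on $[K':K]$, for all $K$ at once, and write $R=R_{K'/K}$. A
  stratification $V_1\sqcup V_2$ induces a stratification of $R(V_1\sqcup V_2)$. Its
  strata lie over the points $\Spec E$ of the finite \'etale scheme of decompositions
  $K'\otimes_KE=E_1\times E_2$, and they are the products
  $R_{E_1/E}(V_1)\times R_{E_2/E}(V_2)$. The same holds with more strata, so $[RV]$
  depends only on $V$ up to piecewise isomorphism. If $V_2=\Aff^1\times A$, the strata
  with $E_2\neq0$ have classes divisible by $\LL$. Hence
  $[R(V_1\sqcup\Aff^1\times A)]\equiv[RV_1]$.

  The hypothesis gives affine schemes $A,B,C$ such that $V\sqcup C\sqcup\Aff^1\times A$
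  and $\Spec K'\sqcup C\sqcup\Aff^1\times B$ are piecewise isomorphic. So
  $[R(V\sqcup C)]\equiv[R(\Spec K'\sqcup C)]$. By induction, the strata with $E_2\neq0$
  contribute equally to both sides. The remaining strata are $RV$ and $\Spec K$.
\end{proof}

\begin{prop}\label{prop_res}
  Let $X$ be a smooth projective complex variety, and let $W\to\Sym^jX$ be a projective
  resolution. Then $[W]\equiv[\Sym^jX]$.
\end{prop}

\begin{proof}
  Let $y$ be a rational point of a variety over a field $K$. By weak factorization, the
  class modulo $\LL$ of the fiber over $y$ of a resolution does not depend on the
  resolution (\cite[\S4.2]{NS}). It therefore depends only on an \'etale neighbourhood of
  $y$. We claim that this class is 1 at every $K$-point of $\Sym^jX$, for every $K$ and
  every smooth quasi-projective $X$ over $K$. The proposition follows by applying the
  claim over the residue field of each scheme point and spreading out.

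  We use induction on $j$. Write $y=\sum m_ix_i$, where the $x_i$ are distinct closed
  points with residue fields $K_i$. The sum map
  \[ \prod_iR_{K_i/K}\bigl(\Sym^{m_i}X_{K_i}\bigr)\longrightarrow\Sym^jX \]
  is \'etale at the point $(m_ix_i)_i$, and Weil restrictions of resolutions are
  resolutions. So if all $m_i<j$, the claim follows by induction from
  lemma \ref{lem_weil}.

  There remains the case $y=jx$ with $x\in X(K)$. Put $d=\dim X$. Taking \'etale
  coordinates at $x$, we see that the class is the base change of the class
  $\varepsilon\in K_0(\Var_\Q)/(\LL)$ attached to the origin of $\Sym^j\Aff^d_\Q$. For a
  resolution $W$ of $\Sym^j\PP^d_\Q$, spreading out now gives
  \[ [W]\equiv[\Sym^j\PP^d]+(\varepsilon-1)[\PP^d]. \]
  The variety $W$ is rational, being birational to a vector bundle over an open subset of
  $\Sym^j\Aff^1$. So $[W]\equiv1$. Also $[\Sym^j\PP^d]\equiv1$, because
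  $[\Sym^a\Aff^i]=\LL^{ai}$ (Totaro; see \cite[4.4]{Got}). Thus $\varepsilon=1$.
\end{proof}

\section{The motivic zeta function}

In this section $k=\C$. For $b\in\Br(X)$, let $b^{(j)}$ be the corestriction of $b$ from
$\C(X\times\Sym^{j-1}X)$ to $\C(\Sym^jX)$. It is unramified, and its pull-back to $X^j$ is
the sum of the $j$ pull-backs of $b$.

\begin{lem}\label{lem_brsym}
  Let $X$ be smooth, projective and rationally connected, of dimension at least 2. Then
  $b\mapsto b^{(j)}$ is an isomorphism $\Br(X)\to\Br_{\nr}(\Sym^jX)$ for all
  $j\geqslant1$.
\end{lem}

\begin{proof}
  Pull-back sends $\Br_{\nr}(\Sym^jX)$ to $\Br(X^j)^{S_j}=\Br(X)$, and it sends $b^{(j)}$
  to $b$. So it is enough to show that an element $b'$ of its kernel is zero.

  Let $U\subset X^j$ be the locus of distinct points. Its complement has codimension at
  least 2, so $\mathcal{O}(U)^*=\C^*$ and $\Pic(U)=\Pic(X)^j$. Since $\Pic(X)$ is
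  torsion-free, $H^1(S_j,\Pic U)=0$. By the Hochschild--Serre spectral sequence, $b'$ is
  the value of some $c\in H^2(S_j,\C^*)$ on the torsor $U\to U/S_j$.

  Choose a map $\PP^1\to X$ which is birational onto its image. It induces a rational map
  $\Sym^j\Aff^1\dashrightarrow U/S_j$, along which our torsor pulls back to the versal
  $S_j$-torsor. The pull-back of $b'$ is unramified on a rational variety, hence zero. So
  $c$ vanishes on the versal torsor, and thus on every $S_j$-torsor over a field
  (\cite[12.3]{GMS}). In particular $b'=0$.
\end{proof}

We now take $n=2$, $c_1=x_1x_2$ and $c_2=x_1$ in case (I). Let $X$ be a smooth projective
model of the corresponding threefold
\begin{equation}\label{eq_X}
  t\,(1+x_1^2+x_2^2)^2-x_1x_2+x_1x_2y_1^2+x_1y_2^2=0.
\end{equation}

\begin{lem}\label{lem_brX}
  The threefold $X$ is unirational, and $\Br(X)=\{0,\alpha\}$ with $\alpha\neq0$.
\end{lem}

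\begin{proof}
  Equation (\ref{eq_X}) defines a conic $C$ over $F$. It has a point with $y_1=1$ over the
  rational field $F(\sqrt{x_1})$, so $X$ is unirational. By lemmas \ref{lem_val} and
  \ref{lem_prod}, $\alpha$ is a non-zero element of $\Br(X)$.

  The class of $C$ is $A=(gx_1,x_2)=\alpha+(g,x_2)$. The map $\Br(F)\to\Br(C)$ is onto,
  with kernel $\{0,A\}$. Let $b\in\Br(F)$ have its image in $\Br(X)$. The valuation of a
  curve $D\subset\PP^2$ extends to $F(C)$ with ramification index 1, in such a way that
  the algebraic closure of $\C(D)$ in the residue field is the extension defined by
  $\partial_DA$. Hence $\partial_Db\in\{0,\partial_DA\}$.

  The class $A$ is ramified at most along the coordinate lines and the curve
  $\Delta=\{g=0\}$. This curve is irreducible. Indeed it is the image, under squaring of the
  coordinates, of the quartic $\sqrt t\,(w^4+u^4+v^4)=w^2uv$, which is smooth since $t$ is
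  transcendental. Also $\Delta$ avoids the three vertices of the coordinate triangle.

  Along each coordinate line, $g$ is a square in the completion. So $(g,x_2)$ is unramified
  there, and the residue of $A$ is that of $\alpha$, namely the ratio of the two other
  coordinates. This residue is itself ramified at both vertices of the line. The second
  residues of $b$ sum to zero at each point (\cite[\S3]{AM}), so $b$ is ramified along all
  three lines or along none. After adding $\alpha$ if necessary, we may assume that it is
  none. Then $b$ or $b+(g,x_2)$ is unramified on $\PP^2$, hence zero. Finally $(g,x_2)$
  and $\alpha$ have the same image in $\Br(C)$.
\end{proof}

\begin{thm}\label{thm_zeta}
  For the unirational threefold $X$, the classes $[\Sym^jX]$ with $j\geqslant1$ are
  algebraically independent over $\Z$ in $K_0(\Var_\C)/(\LL)$. In particular $\zeta_X$ is
  not rational, either over $K_0(\Var_\C)$ or modulo $\LL$.
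\end{thm}

\begin{proof}
  By proposition \ref{prop_res}, it is enough to show that the stable birational type of
  $V=\prod_{i=1}^a\Sym^{j_i}X$ determines the positive integers $j_i$ up to order.

  By lemmas \ref{lem_brsym} and \ref{lem_brX}, the group $\Br_{\nr}(V)$ consists of the
  $2^a$ classes
  \[ b_S=\sum_{i\in S}\alpha^{(j_i)}\in H^2(\C(V)),\qquad S\subset\{1,\dots,a\}. \]
  Put $j_S=\sum_{i\in S}j_i$. The corestriction of a symbol of degree 2 along an extension
  of degree $j$ is a sum of at most $j$ symbols (\cite{RT}), so $h(b_S)\leqslant j_S$. The
  pull-back of $b_S$ to $X^{j_1+\dots+j_a}$ is a sum of $j_S$ symbols whose product is
  non-zero by lemma \ref{lem_prod}. So $h(b_S)=j_S$, and
  \[ \sum_{b\in\Br_{\nr}(V)}T^{h(b)}=\prod_{i=1}^a(1+T^{j_i}). \]
  The left-hand side depends only on the stable birational type of $V$. The right-hand side
  determines the $j_i$: the smallest one is the least positive exponent that occurs, and we
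  may divide by the corresponding factor and repeat.

  The coefficients of a rational series eventually satisfy a linear recurrence, so its
  Hankel determinants of some fixed size eventually vanish. Algebraic independence rules
  this out.
\end{proof}

\begin{rem}
  No Hankel determinant of $\zeta_X$ vanishes, so $\zeta_X$ is not even determinantally
  rational in the sense of \cite{LL04}. The products $X\times\PP^d$ give examples in every
  higher dimension.
\end{rem}

\section{Zero-cycles on hypersurfaces}

Let $X$ be a smooth projective geometrically integral $K$-variety with a rational point
$x$. The projections $X^j\to X$ define $j$ points of $X$ over $K(X^j)$, and we write
$\delta_j$ for the class of their sum.

\begin{defi}
  We denote by $e_j(X)$ the least value of $\trdeg_KL'$, where $L'$ is a subfield of a
  finitely generated purely transcendental extension $L$ of $K(X^j)$, such that
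  $\delta_j\in\CH_0(X_L)$ comes from $\CH_0(X_{L'})$.
\end{defi}

\begin{lem}\label{lem_ej}
  Every variety stably birational to $\Sym^jX$ has dimension at least $e_j(X)$. If
  $\CH_0(X)$ is bounded, then so is the sequence $e_j(X)$.
\end{lem}

\begin{proof}
  The class $\delta_j$ is defined over $K(\Sym^jX)$, and Chow groups do not change under
  purely transcendental extensions. This gives the first statement. If $\CH_0(X)$ is
  bounded with bound $b$, then $\delta_j-(j-b)x$ is the class of an effective cycle of degree
  $b$. That cycle is defined over the residue field of the corresponding point of $\Sym^bX$.
  So $e_j(X)\leqslant b\dim X$.
\end{proof}

We return to case (I) of section \ref{sec_quad}. Equation (\ref{eq_Q}) has degree $n+2$.
Given $d\geqslant n+2$, homogenize it in degree $d$ with the variable $x_0$, and let
$Z\subset\PP^{n+r}_k$ be the resulting hypersurface. Its part $x_0\neq0$ is $Q$. Let
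$Y\subset Q$ be the set of points which map to the generic point of $\Aff^n_k$. It is stable
under generization in $Z$. For a closed point $z\in Z_L$, set
\[ \ev(z)=\cores_{L(z)/L}\bigl(x_1(z),\dots,x_n(z)\bigr) \]
if $z$ lies over $Y$, and $\ev(z)=0$ otherwise. The next lemma is a form of Schreieder's
specialization method.

\begin{lem}\label{lem_ev}
  This defines homomorphisms $\ev:\CH_0(Z_L)\to H^n(L)$, compatible with extensions of
  $L\supset k$.
\end{lem}

\begin{proof}
  Compatibility is the base change formula for corestriction. Let $C\subset Z_L$ be an
  integral curve, and let $f\in L(C)^*$. We must show that $\ev$ kills the divisor of $f$.
  If the generic point of $C$ does not lie over $Y$, then no point of $C$ does. Otherwise
  $L(C)$ contains $F$, and $q$ is isotropic over it.

  Let $v$ be a place of $L(C)/L$ with center $z\in C$. If $z$ lies over $Y$, the $x_i$ are
  units at $z$, and
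  \begin{equation}\label{eq_res}
    \cores_{\kappa(v)/L}\partial_v\bigl((f)\cup\alpha\bigr)
    =v(f)\,[\kappa(v):L(z)]\,\ev(z).
  \end{equation}
  If $z$ does not lie over $Y$, we claim that $\alpha$ vanishes in the completion at $v$, so
  that (\ref{eq_res}) still holds. When $v$ is non-trivial on $F$, this is
  lemma \ref{lem_val}. When $v$ is trivial on $F$, some $y_i$ has a pole at $v$. Dividing
  (\ref{eq_Q}) by the square of a $y_i$ with the largest pole shows that
  $\fdiag{c_1,\dots,c_r}$ is isotropic over $\kappa(v)$. So $\alpha$ vanishes over
  $\kappa(v)$, and hence in the completion.

  The left-hand sides of (\ref{eq_res}) sum to zero by Weil reciprocity.
\end{proof}

\begin{thm}\label{thm_hyp}
  Let $N\geqslant3$ and $d\geqslant\log_2N+2$. Let $X\subset\PP^{N+1}_\C$ be a hypersurface
  of degree $d$ whose coefficients are algebraically independent over $\Q$. Then
  \[ e_j(X)\geqslant j\lceil\log_2N\rceil\qquad\text{for all }j\geqslant1. \]
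  In particular $\CH_0(X)$ is unbounded, and the $\Sym^jX$ fall into infinitely many stable
  birational types.
\end{thm}

\begin{proof}
  Put $n=\lceil\log_2N\rceil$ and $r=N-n+1$. Then $n\geqslant2$, $d\geqslant n+2$ and
  $2\leqslant r\leqslant2^n-1$. So we may form $Z\subset\PP^{N+1}_k$ as above, with
  $k=\overline{\Q(t)}$.

  Lift the coefficients of $Z$ to algebraically independent elements of $k[[\lambda]]$. This
  gives a hypersurface $\mathcal{X}$ over $k[[\lambda]]$ with special fiber $Z$. Some
  isomorphism from $\C$ to an algebraic closure of $k((\lambda))$ takes $X$ to the geometric
  generic fiber of $\mathcal{X}$, so we may work with the latter.

  Suppose that $\delta_j$ comes from a subfield of transcendence degree $e$. All the data
  descend to some $K_1=k((\lambda^{1/a}))$. So there are fields
  \[ K_1\subset L'\subset L=K_1(X^j)(u_1,\dots,u_p),\qquad\trdeg_{K_1}L'\leqslant e, \]
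  such that $\delta_j\in\CH_0(X_L)$ comes from $\CH_0(X_{L'})$.

  The $j$-fold fiber power of $\mathcal{X}$ is smooth over the base at the generic point of
  $Q^j$. This point defines a discrete valuation of $K_1(X^j)$, and we take its Gauss
  extension to $L$. It has uniformizer $\lambda^{1/a}$ and residue field
  $\kappa=k(Q^j)(u_1,\dots,u_p)$. Its restriction to $L'$ has the same uniformizer, and a
  residue field $\kappa'$ with $\trdeg_k\kappa'\leqslant e$.

  The specialization maps $\CH_0(X_L)\to\CH_0(Z_\kappa)$ and
  $\CH_0(X_{L'})\to\CH_0(Z_{\kappa'})$ of \cite[20.3]{Ful} are compatible with extension of
  scalars. The first one sends $\delta_j$ to the sum of the $j$ generic points of $Q$.
  Applying $\ev$, we find that $\alpha_1+\dots+\alpha_j\in H^n(\kappa)$ comes from
  $H^n(\kappa')$. Lemma \ref{lem_prod} and corollary \ref{cor_trdeg}(i) give $e\geqslant nj$.
  The last statement follows from lemma \ref{lem_ej}.
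\end{proof}

\section{A geometrically rational threefold}

On a geometrically rational variety, an unramified class becomes constant over a fixed finite
extension of the base field. In the example below this extension is $K(\sqrt s)$, and the class
is a multiple of $(s)$, so all its higher divided powers vanish. We use
proposition \ref{prop_gamma}(iii) instead.

\begin{thm}\label{thm_rat}
  Let $K=\C(s)$, and let $X$ be a smooth projective model of the threefold
  \[ t\,(1+x_1^2+x_2^2)^2-x_1x_2+x_1x_2\,(y_1^2+sy_2^2)=0. \]
  Then $X$ has a $K$-point and is rational over $K(\sqrt s)$, but $e_j(X)\geqslant2j$ for all
  $j\geqslant1$. In particular $\CH_0(X)$ is unbounded.
\end{thm}

\begin{proof}
  The affine threefold has smooth points with coordinates in $\C$ and $y_2=0$, so
  $X(K)\neq\emptyset$ by the Lang--Nishimura lemma. Over $K(\sqrt s)$ the form
  $y_1^2+sy_2^2$ is a product of two coordinates, so $X$ becomes rational.

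  We are in case (II), with $n=2$, $c_1=x_1x_2$ and $c_2=sx_1x_2$. By lemma \ref{lem_val},
  $\theta=(s)\cup\alpha$ is unramified. Its value on $\delta_j$ is
  $(s)\cup(\alpha_1+\dots+\alpha_j)$. Suppose that $\delta_j$ comes from
  $z\in\CH_0(X_{L'})$. Then this value comes from $\theta(z)\in H^3(L')$, which is killed by
  $L'(\sqrt s)$ since $\theta$ is. Lemma \ref{lem_prod} and corollary \ref{cor_trdeg}(ii) give
  $\trdeg_\C L'\geqslant2j+1$, that is, $\trdeg_KL'\geqslant2j$.
\end{proof}

\section{Arbitrary Brauer classes}

We do not know whether the analogue of lemma \ref{lem_prod} holds for every non-zero
unramified class. In degree 2 the question can be avoided by using the index in place of the
height.

\begin{thm}\label{thm_top}
  Let $X$ be a smooth projective rationally connected complex variety with $\Br(X)\neq0$.
  Then $\zeta_X$ is not rational modulo $\LL$, and $\CH_0(X)$ is unbounded.
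\end{thm}

\begin{proof}
  The group $\pi_2(X)=H_2(X,\Z)$ has a direct summand $\Z/e$ with $e\geqslant2$. It gives a map
  to $X(\C)$ from the Moore space $M$, obtained by attaching a $3$-cell to $S^2$ with degree
  $e$. This map induces a surjection $\Br(X)\to H^3(M,\Z)=\Z/e$. Choose $b\in\Br(X)$ mapping to
  the class of the $3$-cell.

  The $b$-twisted complex $K$-theory spectrum of $M$ is the fiber of the map from the
  $K$-theory of $S^2$ to its reduced $K$-theory given by $(\rho,x)\mapsto ex\pm\rho$, where
  $\rho$ is the rank. It is therefore a free $KU$-module of rank one, whose generator has rank
  $\pm e$. By the K\"unneth formula, every class on $M^j$ twisted by the sum of the $j$ copies
  of $b$ has rank divisible by $e^j$. On a smooth projective variety, the index of a Brauer
  class is the rank of some twisted topological $K$-class (\cite{AW}). So the pull-back of
  $b^{(j)}$ to $X^j$ has index at least $e^j$, and so does $b^{(j)}$.

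  Suppose that $\zeta_X$ is rational modulo $\LL$. Then its coefficients lie in a finitely
  generated subring. By proposition \ref{prop_res}, every $\Sym^jX$ is then stably birational
  to a product of varieties taken from a fixed finite list, and the factors are rationally
  connected. By lemma \ref{lem_brsym}, at most $\log_2|\Br(X)|$ of the factors have a non-zero
  Brauer group. So the index of $b^{(j)}$ is bounded independently of $j$, a contradiction.

  Suppose that $\CH_0(X)$ is bounded, with bound $a$. Then $b(\delta_j)$ is the value of $b$ on
  an effective cycle of degree $a$. Its index is at most the $a$th power of the index of $b$,
  which is again a contradiction.
\end{proof}

\begin{rem}
  Theorem \ref{thm_top} applies to the Artin--Mumford threefolds of \cite{AM}. It does not
  apply to the hypersurfaces of theorem \ref{thm_hyp}, which have trivial Brauer group, and we
  do not prove that their zeta functions are irrational. Our arguments also say nothing about
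  the ring obtained by inverting $\LL$.
\end{rem}

\end{document}
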